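# A geometric characterization of quasispheres, and bi-Lipschitz unknotting in codimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$, $n\ne4$. We prove that a topological $(n-1)$-sphere in $\mathbb R^n$ is the image of the round sphere under a quasiconformal map of $\mathbb R^n$ if and only if it is quasisymmetric to $S^{n-1}$ and the superlevel sets of its distance function are simply connected in a scale-invariant sense. Together with the Bonk–Kleiner theorem, this characterizes quasispheres in $\mathbb R^3$. More generally, we determine which quasisymmetric and bi-Lipschitz embeddings $\mathbb R^k\to\mathbb R^n$, $k\neq n-2$, extend to $\mathbb R^n$. In particular, for $n\ge5$ every bi-Lipschitz embedding of codimension at least three extends to a bi-Lipschitz homeomorphism.

## 1. Introduction

A *quasisphere* is the image of $S^{n-1}$ under a quasiconformal homeomorphism of $\mathbb R^n$. An embedding $f$ is *$\eta$-quasisymmetric*, for a homeomorphism $\eta$ of $[0,\infty)$, if $|x-a|\le t|x-b|$ implies $|fx-fa|\le\eta(t)|fx-fb|$.

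Vellis and Wu [VW1] studied the sets of constant distance from a Jordan curve, and used them in [VW2] to construct quasispheres in $\mathbb R^3$. The problem behind this work is to characterize quasispheres geometrically. It has two parts: decide whether a surface has a quasisymmetric parametrization, and decide whether that parametrization extends to the ambient space. We solve the second part in every dimension $n\geq3$ except $4$.

### Previous results

In the plane, Ahlfors [Ah] characterized quasicircles, and every quasisymmetric or bi-Lipschitz embedding of the line extends [Tu]. Bonk and Kleiner [BK] characterized the metric spaces quasisymmetric to $S^2$. But extension fails in $\mathbb R^3$, where a bi-Lipschitz sphere can be wild. The main positive results for spheres and planes have assumed one of the following.

* Quasiconformal or bi-Lipschitz collars or flattening charts are already given (Gehring [Ge], Gauld–Väisälä [GV]).
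* The image is the standard plane, or the map is close to a similarity (Tukia–Väisälä [TV3, TV4]).
* The surface comes from a special construction (Bishop [Bi], David–Toro [DT], Meyer [Me], Vellis–Wu [VW2]).

Necessary conditions were found by Heinonen–Yang [HY] and Alestalo (see [AV]). Meyer wrote that a classification of quasispheres in $\mathbb R^3$ "seems to be out of reach" [Me, §1.2]. See [DK] for a recent account of bi-Lipschitz extension in dimensions above two.

### New results

Loops and discs are continuous maps of $S^1$ and $D^2$. Diameters and distances refer to their images. For a closed set $\Sigma\subset\mathbb R^n$ put
$$\Delta_\varepsilon=\{z:\operatorname{dist}(z,\Sigma)>\varepsilon\}.$$
Following [HY, AV], the complement of $\Sigma$ is *$(1,C)$-uniform* if each loop $\gamma$ in it bounds a disc $D$ in it with
$$\operatorname{diam}D\le C\operatorname{diam}\gamma,\qquad \operatorname{dist}(z,\gamma)\le C\operatorname{dist}(z,\Sigma)\quad(z\in D).\tag{1}$$

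**Theorem A.** *Let $n\ge3$, $n\ne4$, and let $\Sigma\subset\mathbb R^n$ be a topological $(n-1)$-sphere. The following are equivalent, with constants depending only on each other and on $n$.*

(a) *$\Sigma$ is a quasisphere.*

(b) *$\Sigma$ is quasisymmetric to $S^{n-1}$, and its complement is $(1,C)$-uniform for some $C$.*

(c) *$\Sigma$ is quasisymmetric to $S^{n-1}$, and there is $C$ such that, for all $\varepsilon>0$,*
$$\text{every loop }\gamma\text{ in }\Delta_\varepsilon\text{ bounds a disc in }\Delta_{\varepsilon/C}\text{ of diameter at most }C\operatorname{diam}\gamma.\tag{2}$$

Condition (2) is the analogue for loops of the property of quasicircles in [VW1, Lemma 4.6]. Inserting the results of [BK] into (c) removes all reference to a parametrization.

**Corollary B.** *A topological 2-sphere in $\mathbb R^3$ is a quasisphere if and only if it is linearly locally connected, satisfies the combinatorial modulus condition of [BK], and satisfies (2). An Ahlfors 2-regular 2-sphere in $\mathbb R^3$ is a quasisphere if and only if it is linearly locally connected and satisfies (2).*

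Theorem A comes from an extension theorem. Throughout the paper,
$$n\ge3,\qquad n\ne4,\qquad 1\le k\le n-1,\qquad k\ne n-2,$$
and $\mathbb R^k=\mathbb R^k\times\{0\}\subset\mathbb R^n$. An embedding $f:\mathbb R^k\to\mathbb R^n$ is *flat* if it extends to a homeomorphism of $\mathbb R^n$. Its *rescalings* are the maps
$$y\mapsto\frac{f(x+ty)-f(x)}{|f(x+te_1)-f(x)|},\qquad x\in\mathbb R^k,\ t>0.$$

**Theorem C.** *For an $\eta$-quasisymmetric embedding $f:\mathbb R^k\to\mathbb R^n$, the following are equivalent.*

(i) *$f$ extends to a quasiconformal homeomorphism of $\mathbb R^n$.*

(ii) *The complement of $f(\mathbb R^k)$ is $(1,C)$-uniform for some $C$.*

(iii) *Every locally uniform limit of rescalings of $f$ is flat.*

*Under (ii), the dilatation of the extension can be bounded in terms of $n,\eta,C$. If moreover $f$ is $L$-bi-Lipschitz, it has an $L'(n,L,C)$-bi-Lipschitz extension.*

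**Theorem D.** *Let $n\ge5$ and $k\le n-3$. Every $L$-bi-Lipschitz embedding $\mathbb R^k\to\mathbb R^n$ extends to an $L'(n,L)$-bi-Lipschitz homeomorphism of $\mathbb R^n$. Every quasisymmetric embedding $\mathbb R^k\to\mathbb R^n$ whose image has Assouad dimension less than $n-2$ extends to a quasiconformal homeomorphism.*

Theorem D is the bi-Lipschitz counterpart of the Zeeman–Stallings unknotting theorem, and it assumes no local flatness. It fails in codimensions one and two, because of wild spheres and knots.

We do not treat $n=4$ or $k=n-2$. Our constants come from compactness and are not explicit.

### The main step

Call $f$ *normalized* if $f(0)=0$ and $|f(e_1)|=1$. The normalized $\eta$-quasisymmetric embeddings form a compact set under locally uniform convergence [TV1]. They satisfy $|f(x)|\ge1/\eta(1/|x|)$. So, setting $f(\infty)=\infty$, they also form a compact set of embeddings $S^k\to S^n$.

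**Theorem E.** *Let $\mathcal K$ be a compact set of flat, normalized, $\eta$-quasisymmetric embeddings $\mathbb R^k\to\mathbb R^n$ that is closed under rescaling. Then every $f\in\mathcal K$ has a $K(\mathcal K)$-quasiconformal extension to $\mathbb R^n$. If $f$ is $L$-bi-Lipschitz, this extension is $L'(\mathcal K,L)$-bi-Lipschitz.*

The proof has four stages.

1. Effros' theorem gives, at each location and scale, a topological extension of $f$ that is well behaved there (§4).
2. Locations and scales form a hyperbolic space. Its $\ell^\infty$-cohomology vanishes in degrees at least two, so these extensions can be chosen uniformly continuously (§5).
3. We glue the extensions belonging to one scale (§6).
4. We glue the scales, and apply the Sullivan–Tukia–Väisälä approximation theorem (§7).

Gluing over finitely many colour classes of cubes follows Carleson and Tukia–Väisälä [TV3]. The use of bounded cochains as obstructions is familiar from work of Gromov and Block–Weinberger. The radial squeeze in §7 goes back to M. Brown and Kister.

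## 2. Quoted results

Let $\mathrm{Top}$ be the homeomorphism group of $\mathbb R^n$ with the compact-open topology. It is the stabilizer of $\infty$ in the Polish group $\mathrm{Homeo}(S^n)$. Fix a metric on it. Let $G\subset\mathrm{Top}$ be the subgroup fixing $\mathbb R^k$ pointwise. Products denote compositions. A homeomorphism is *supported in* a set if it is the identity outside that set.

A compact set $\Sigma\subset S^n$ is *1-LCC* if every neighbourhood $V$ of a point of $\Sigma$ contains a neighbourhood $V'$ of that point such that loops in $V'\setminus\Sigma$ contract in $V\setminus\Sigma$.

**(Q1) Flatness.** *An embedding $S^k\to S^n$ with 1-LCC image extends to a homeomorphism of $S^n$.*

In codimension one this is due to Bing [Bg] for $n=3$ and to Černavskii and Daverman for $n\ge5$, together with the generalized Schoenflies theorem. In codimension at least three it follows from the taming theorems of Bryant–Seebeck, Černavskii and Miller, and Zeeman–Stallings unknotting. See [DV, Chapters 5 and 7].

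**(Q2) Effros' theorem.** *If a Polish group acts continuously and transitively on a Polish space, the orbit maps are open* [Ef]. *Hence each compact subset of the space is the image, under an orbit map, of a compact subset of the group* [Bo, IX.2.10].

**(Q3) Deformation** ([EK, §§5, 7], [Si]). *Let $B\subset U\subset\mathbb R^n$, with $B$ compact and $U$ open, and let $A,A'$ be closed sets with $A\subset\operatorname{int}A'$. Consider the embeddings $h:U\to\mathbb R^n$ that are the identity on $U\cap(\mathbb R^k\cup A')$ and satisfy $h^{-1}(\mathbb R^k)=U\cap\mathbb R^k$. On a compact-open neighbourhood of the inclusion there is a continuous map $h\mapsto h'$ that fixes the inclusion and has the following properties. The map $h'$ is an embedding of $U$ with the same image as $h$. It equals $h$ outside a fixed compact subset of $U$, and it is the identity on $B$ and on $U\cap(\mathbb R^k\cup A)$.*

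**(Q4) Components.** *$G$ has two path components.*

For $k=n-1$ this is the Alexander trick on each side of $\mathbb R^k$. For $k\le n-3$, the topological Stiefel manifold $\mathrm{Top}/G$ is $(n-k-1)$-connected [La, p. 147], and $\mathrm{Top}$ has two components [Ki].

**(Q5) Bounded primitives** ([Mi], with the open mapping theorem for the constant). *Let $X$ be the universal cover of a triangulated closed hyperbolic manifold, and let $d\ge2$. There is $M$ such that every bounded real simplicial $d$-cocycle $c$ on $X$ is the coboundary of a cochain $b$ with $\|b\|_\infty\le M\|c\|_\infty$.*

The quasihyperbolic metric $k_\Omega$ of a proper subdomain $\Omega\subset\mathbb R^n$ has length element $|dz|/\operatorname{dist}(z,\partial\Omega)$.

**(Q6) Approximation** ([TV2, §7], based on Sullivan's theory). *Let $n\ne4$. Let $\Phi:\Omega\to\Omega'$ be a homeomorphism between proper subdomains of $\mathbb R^n$, and suppose $\Phi$ and $\Phi^{-1}$ have modulus of continuity $\varphi$ in the quasihyperbolic metrics. Then there is a homeomorphism $\Phi':\Omega\to\Omega'$ that is $M(n,\varphi)$-bi-Lipschitz in these metrics and satisfies $k_{\Omega'}(\Phi z,\Phi'z)\le1$ for all $z$.*

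## 3. Cutting off homeomorphisms

**Lemma 1.** *Let $K\subset\mathbb R^n$ be compact and $\delta>0$. There are a neighbourhood $\mathcal U$ of the identity in $G$ and a continuous map $\kappa:\mathcal U\to G$ such that:*

* *$\kappa(g)=g$ on $K$;*
* *$\kappa(g)z=z$ if $\operatorname{dist}(z,K)\ge\delta$, or if $g$ is the identity on $B(z,\delta)$.*

*Proof.* Take the cubes of a grid of side $\ell$ that meet $K$. Colour them with $M=2^n$ colours by the parities of their coordinates. The open $\ell/2$-neighbourhoods $U_Q$ of cubes $Q$ of one colour are disjoint. Choose $\ell$ so that $M\operatorname{diam}U_Q<\delta$.

Put $g_0=g$. We construct $g_i\in G$ equal to the identity on the closed $4^{-i}\ell$-neighbourhood of the cubes of the first $i$ colours. To get $g_i$, apply (Q3) to $g_{i-1}|U_Q$ for each $Q$ of colour $i$. Take $B$ to be the closed $4^{-i}\ell$-neighbourhood of $Q$, and take $A$ and $A'$ to be the closed $4^{-i}\ell$- and $4^{1-i}\ell$-neighbourhoods of the earlier cubes. For $g$ near the identity, all $g_i$ are defined and depend continuously on $g$.

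Set $\kappa(g)=g_M^{-1}g$. It is supported in $\bigcup U_Q$. After shrinking $\mathcal U$, the map $g_M$ is the identity on $g(K)$, so $\kappa(g)=g$ on $K$.

No change is made in $U_Q$ when $g_{i-1}|U_Q$ is the identity. So if $g$ is the identity on $B(z,\delta)$, then $g_i$ is the identity on $B(z,\delta-i\operatorname{diam}U_Q)$. Hence $\kappa(g)z=z$. ∎

**Lemma 2.** *Let $K\subset\mathbb R^k$ be compact and $\delta>0$. Let $\mathcal P$ be a compact set of paths $T=(T_\tau)_{0\le\tau\le1}$ in $G$ starting at the identity. There are $\delta'\in(0,\delta)$ and a continuous map $T\mapsto\widetilde T$, from $\mathcal P$ to paths in $G$ starting at the identity, such that:*

* *$\widetilde T_\tau=T_\tau$ on the $\delta'$-neighbourhood of $K$ in $\mathbb R^n$;*
* *$\widetilde T_\tau z=z$ if $\operatorname{dist}(z,K)\ge\delta$, or if every $T_\sigma$ is the identity on $B(z,\delta)$.*

*Proof.* Apply Lemma 1, with parameter $\delta/2$, to the closed $\delta/2$-neighbourhood $K'$ of $K$. Choose $N$ so that $T_\sigma^{-1}T_\tau\in\mathcal U$ whenever $T\in\mathcal P$ and $|\sigma-\tau|\le1/N$. With $\tau_i=\min(\tau,i/N)$, put
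$$\widetilde T_\tau=\kappa(T_{\tau_0}^{-1}T_{\tau_1})\cdots\kappa(T_{\tau_{N-1}}^{-1}T_{\tau_N}).$$
The maps $T_\sigma^{-1}T_\tau$ form a compact set and fix $K$. So they all send some $\delta'$-neighbourhood of $K$ into $K'$. On that neighbourhood the product telescopes to $T_\tau$. The second assertion holds for each factor. ∎

**Lemma 3.** *A precompact family of maps $S^i\to G$, $i\ge0$, meets only finitely many free homotopy classes. Its null-homotopic members have extensions to $D^{i+1}$ that form a precompact family.*

*Proof.* Use Lemma 1 with $K$ the closed unit ball. Each $g\in\mathcal U$ factors continuously as $\kappa(g)g'$, where $\kappa(g)$ is supported in a fixed ball and $g'$ is the identity on $K$. Conjugate the first factor by dilations shrinking its support to $0$, and the second by dilations expanding $K$ to all of $\mathbb R^n$. This contracts $\mathcal U$ to the identity within $G$.

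Let $\mathcal U'\subset\mathcal U$ be a closed neighbourhood of the identity. The family contains finitely many maps $u_j$ such that, for each member $u$, some $u_j^{-1}u$ takes values in $\mathcal U'$. The contraction gives a homotopy from $u$ to $u_j$ that depends continuously on $u$, so these homotopies form a precompact family. If $u_j$ is null-homotopic, follow the homotopy by one fixed extension of $u_j$. ∎

## 4. A compact set of extensions

In §§4–7, $\mathcal K$ is as in Theorem E. **All constants, moduli of continuity and compact sets depend only on $\mathcal K$, and not on the member $f\in\mathcal K$.**

**Lemma 4.** *There is a compact set $\widetilde{\mathcal K}\subset\mathrm{Top}$ containing an extension of each $f\in\mathcal K$.*

*Proof.* The embeddings $S^k\to S^n$ form a $G_\delta$ subset of $C(S^k,S^n)$. Let $\mathcal F$ be the set of those that extend to homeomorphisms of $S^n$. The group $\mathrm{Homeo}(S^n)$ acts transitively on $\mathcal F$, and every extension of a member of $\mathcal K$ fixes $\infty$. By (Q2), it suffices to show that $\mathcal F$ is a $G_\delta$ set, and hence Polish.

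*Case $k\le n-3$.* Let $(u_m)$ be dense in $C(D^2,S^n)$. Let $O_{m,j}$ be the set of embeddings $g$ such that some disc at distance less than $1/j$ from $u_m$ misses $g(S^k)$. This set is open, and it contains $\mathcal F$ by general position.

Suppose $g$ lies in every $O_{m,j}$. A small loop missing $g(S^k)$ bounds a small disc in $S^n$. Move this disc off $g(S^k)$ by so little that the old and new boundary loops are joined by a short homotopy missing $g(S^k)$. Thus $g(S^k)$ is 1-LCC. By (Q1), $\mathcal F=\bigcap O_{m,j}$.

*Case $k=n-1$.* Let $U_1,U_2$ be the two sides of $\Sigma=g(S^{n-1})$. Say that $g\in O_j$ if each $\overline{U_i}$ has a compact neighbourhood $W_i$ and a continuous map $r_i:W_i\to U_i$ moving points by less than $1/j$. Pushing along a collar shows that $\mathcal F\subset O_j$.

To see that $O_j$ is open, choose compact connected sets $C_i\subset U_i$ containing $r_i(W_i)$ and $S^n\setminus\operatorname{int}W_{3-i}$. An embedding $g'$ near $g$ is homotopic to $g$ in the complement of $C_1\cup C_2$. By invariance of winding numbers, its image separates $C_1$ from $C_2$. The closure of its side containing $C_i$ misses $C_{3-i}$, so it lies in $\operatorname{int}W_i$. The same $W_i$ and $r_i$ therefore work for $g'$.

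Suppose $g\in\bigcap O_j$ and $a\in\Sigma$. By Tietze's theorem there is a retraction $r$ of $S^n$ onto an $(n-1)$-cell neighbourhood of $a$ in $\Sigma$. A loop in $U_i$ near $a$ bounds a disc $u$ in $S^n$ near $a$. Replace $u$ by $r\circ u$ on $u^{-1}(S^n\setminus U_i)$. This gives a small disc in $\overline{U_i}$ with the same boundary. For $j$ large, $r_i$ moves this disc into $U_i$ and changes its boundary by a short homotopy in $U_i$. So $\Sigma$ is 1-LCC, and $\mathcal F=\bigcap O_j$ by (Q1). ∎

## 5. Choosing the extensions continuously

Let $\mathbb H$ be the group of similarities $\alpha(z)=x+tz$ of $\mathbb R^n$, with $x\in\mathbb R^k$ and $t>0$. Write $\alpha=(x,t)$. The hyperbolic metric $d$ of this upper half-space is left invariant. For $f\in\mathcal K$ define
$$\rho(x,t)=|f(x+te_1)-f(x)|,\qquad\beta_\alpha(z)=f(x)+\rho(x,t)z,$$
$$E_f=\{F\in\mathrm{Top}:F|\mathbb R^k=f\}.$$
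The set $E_f$ is a coset $FG$. For $F\in E_f$ and $g\in G$ put
$$F^\alpha=\beta_\alpha^{-1}F\alpha,\qquad g^\alpha=\alpha^{-1}g\alpha.$$
Then $(Fg)^\alpha=F^\alpha g^\alpha$, and $F^\alpha$ extends the rescaling $f_\alpha=\beta_\alpha^{-1}f\alpha\in\mathcal K$.

Let $Y\subset\mathbb H$. A system of maps $s=s_f:Y\to E_f$, one for each $f\in\mathcal K$, is *controlled* if the following holds for each $R$. As $\alpha\in\mathbb H$ and $f\in\mathcal K$ vary, the maps
$$p\mapsto s(p)^\alpha\qquad(p\in Y,\ d(p,\alpha)\le R)$$
take values in one compact subset of $\mathrm{Top}$ and have one modulus of continuity.

If $d(\alpha,\alpha')$ is bounded, then $\alpha^{-1}\alpha'$ lies in a compact set of similarities. By quasisymmetry, so does $\beta_\alpha^{-1}\beta_{\alpha'}$. Hence control may be checked locally, using any $\alpha$ at bounded distance.

**Proposition 5.** *There is a controlled system $s:\mathbb H\to E_f$.*

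*Proof.* Let $X$ be a triangulation of $\mathbb H$ lifted from a smooth triangulation of a closed hyperbolic $(k+1)$-manifold. Write $X^i$ for its skeleta and $\partial^*$ for the coboundary. On a skeleton, control can be checked simplex by simplex, with $\alpha$ a vertex.

*Claim.* Let $A$ be an abelian group, $S\subset A$ a finite set, and $m\ge2$. There is a finite set $S'\subset A$ such that every $m$-cocycle on $X$ with values in $S$ is the coboundary of a cochain with values in $S'$.

To prove this, we may assume that $A$ is finitely generated, and then that it is cyclic. If $A$ is finite, the claim holds because $X$ is contractible. Let $A=\mathbb Z$. Write the cocycle as $c=\partial^*b_0=\partial^*b_1$, with $b_0$ integral and $b_1$ real and bounded as in (Q5). Since $m-1\ge1$, we have $b_0-b_1=\partial^*a$ for a real cochain $a$. Then
$$b_0-\partial^*\lfloor a\rfloor=b_1+\partial^*(a-\lfloor a\rfloor)$$
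is an integral primitive of $c$, bounded in terms of $S$. This proves the claim.

*Vertices.* Fix a path component $E_f^0$ of $E_f$. For a vertex $\alpha$, choose $\widetilde F\in\widetilde{\mathcal K}$ extending $f_\alpha$ and put $s(\alpha)=\beta_\alpha\widetilde Fe\alpha^{-1}$. Here $e$ is one of two fixed representatives of the components of $G$, chosen so that $s(\alpha)\in E_f^0$. This is possible by (Q4), and the resulting system is controlled.

*Induction.* Suppose $s:X^i\to E_f^0$ is controlled. For an $(i+1)$-simplex $\sigma$ with a vertex $\alpha$, define
$$u_\sigma(p)=\big(s(\alpha)^{-1}s(p)\big)^\alpha\in G,\qquad p\in\partial\sigma.$$
Viewed as maps on the boundary of a standard simplex, the $u_\sigma$ form a precompact family. If they are all null-homotopic, extend them by Lemma 3. Then $s(p)=s(\alpha)\,\alpha u_\sigma(p)\alpha^{-1}$ is a controlled extension to $X^{i+1}$. For $i=0$ they are null-homotopic, by the choice of $E_f^0$.

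Let $i\ge1$. Left translation identifies $E_f^0$ with the identity path component $G_0$ of $G$. As $G_0$ is a topological group, $A=\pi_i(G_0)$ is abelian and $\pi_1(G_0)$ acts trivially on it. Thus there is the usual obstruction cocycle
$$c(\sigma)=[s|\partial\sigma]\in A.$$
We have $c(\sigma)=[u_\sigma]$, because $\mathbb H$ and $E_f^0$ are path connected. By Lemma 3, $c$ takes values in a finite set independent of $f$. By the claim, $c=\partial^*b$, where $b$ also takes values in such a set.

Represent each possible value of $-b$ by one fixed map from the standard $i$-simplex to $G_0$ that sends the boundary to the identity. On an $i$-simplex $\tau$ with a vertex $\alpha$, replace $s(p)$ by $s(p)\,\alpha v(p)\alpha^{-1}$, where $v$ represents $-b(\tau)$. Only finitely many maps $v$ occur, so the new system is controlled. Its obstruction cocycle is $c-\partial^*b=0$. It therefore extends to $X^{i+1}$ as above. ∎

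## 6. Gluing at one scale

Put $R=1+2\sqrt k$. Say that $s$ is *$\delta$-coherent over* $A\subset\mathbb H$ if
$$s(x,t)=s(y,t)\ \text{ on }B(y,\delta t)\qquad\text{whenever }(y,t)\in A,\ |x-y|\le Rt.$$
Balls and neighbourhoods in this section and the next are taken in $\mathbb R^n$.

**Proposition 6.** *For some $\delta>0$ there is a controlled system that is $\delta$-coherent over $\mathbb H$.*

*Proof.* For $a=(m,j)\in\mathbb Z^k\times\mathbb Z$ put
$$\ell_a=2^j,\quad x_a=2^jm,\quad\alpha_a=(x_a,\ell_a),\quad Q_a=\alpha_a([0,1]^k),\quad A_a=Q_a\times[\ell_a,2\ell_a].$$
The boxes $A_a$ cover $\mathbb H$. Colour them by $(m\bmod2,\ j\bmod3)$. Fix a continuous function $\chi:\mathbb H\to[0,1]$ with compact support in $\{1/2<t<4\}$, equal to $1$ on $\{|x|\le3R,\ 1\le t\le2\}$. Put $\chi_a(p)=\chi(\alpha_a^{-1}p)$.

Start with Proposition 5 and treat the colours in turn. Suppose $s$ is controlled and $\delta$-coherent, with $\delta\le1$, over the union $A$ of the boxes of earlier colours. For $a$ of the current colour and $p=(x,t)\in\operatorname{supp}\chi_a$, consider the path in $G$
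$$T^{a,p}_\tau=s(x,t)^{-1}\,s\big((1-\tau)x+\tau x_a,\,t\big).$$
By control, the conjugates $(T^{a,p})^{\alpha_a}$ lie in a compact set of paths and depend equicontinuously on $p$. Apply Lemma 2 with $K=[0,1]^k$ and parameter $\delta/8$, and conjugate back. We obtain paths $\widetilde T^{a,p}$ supported in the $\delta\ell_a/8$-neighbourhood of $Q_a$. Define
$$s'(p)=s(p)\prod_a\widetilde T^{a,p}_{\chi_a(p)},$$
where $a$ runs over the indices of the current colour with $\chi_a(p)\ne0$. There are boundedly many factors. They all have the same $j$, so their supports are disjoint and they commute. The continuity in Lemma 2 shows that $s'$ is controlled.

*Coherence over $A$ is kept.* Let $(y,t)\in A$, $|x-y|\le Rt$ and $p=(x,t)$. Suppose $\chi_a(p)\ne0$ and the support of $\widetilde T^{a,p}$ meets $B(y,\delta t/2)$. Then $\ell_a<2t$, and so
$$|x_a-y|\le\sqrt k\,\ell_a+\delta\ell_a/8+\delta t/2\le Rt.$$
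The whole segment $[x,x_a]$ therefore lies within $Rt$ of $y$. By coherence, every $T^{a,p}_\tau$ is the identity on $B(y,\delta t)$. By Lemma 2, every $\widetilde T^{a,p}_\tau$ is the identity on $B(y,\delta t/2)$. Hence $s'(x,t)=s(x,t)$ on that ball, and $s'$ is $\delta/2$-coherent over $A$.

*Coherence over $A_a$ is gained.* Let $(y,t)\in A_a$ and $|x-y|\le Rt$. Then $\chi_a(x,t)=1$. On the $\delta'\ell_a$-neighbourhood of $Q_a$, with $\delta'$ from Lemma 2,
$$s'(x,t)=s(x,t)\,T_1^{a,(x,t)}=s(x_a,t).$$
This does not depend on $x$, so $s'$ is $\delta'/2$-coherent over $A_a$.

There are finitely many colours, so the process ends. ∎

Fix such a system $s$. The maps $s(\alpha)^\alpha$ fix $0$ and lie in a compact set. So there are positive functions $c$ and $\omega$, with $\omega(\theta)\to0$ as $\theta\to0$, such that
$$B\big(f(y),c(\theta)\rho(y,t)\big)\subset s(y,t)\big(B(y,\theta t)\big)\subset B\big(f(y),\omega(\theta)\rho(y,t)\big).\tag{3}$$

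Let $\pi$ be the orthogonal projection onto $\mathbb R^k$, and let $N(r)=\{z:\operatorname{dist}(z,\mathbb R^k)<r\}$. Define
$$F_t(z)=s(\pi z,t)(z),\qquad z\in N(\delta t).$$
Coherence gives
$$F_t=s(y,t)\quad\text{on }B(y,\delta t),\qquad\text{for all }y\in\mathbb R^k.\tag{4}$$

We check that $F_t$ is injective on $N(\theta t)$ if $\theta\le\delta/2$ and $4\omega(\theta)\eta(2/\delta)\le1$. Let $z,z'\in N(\theta t)$ have projections $y,y'$. If $|y-y'|<\delta t/2$, both points lie in $B(y,\delta t)$ and (4) applies. Otherwise $\rho(y,t)$ and $\rho(y',t)$ are at most $\eta(2/\delta)|f(y)-f(y')|$. Then (3) gives $|F_tz-F_tz'|\ge\frac12|f(y)-f(y')|>0$.

Replace $\delta$ by such a $\theta$. Now $F_t:N(\delta t)\to\mathbb R^n$ is an open embedding that extends $f$ and satisfies (4).

## 7. Gluing the scales

Quasisymmetry gives $\rho(y,t)\le\eta(1/\Lambda)\rho(y,\Lambda t)$. By (3) we can fix $\Lambda\ge4$ so that
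$$F_t\big(B(y,\delta t)\big)\subset F_{\Lambda t}\big(B(y,\delta\Lambda t/4)\big)\qquad\text{for all }y,t.\tag{5}$$
For $j\in\mathbb Z$ put $t_j=\Lambda^j$ and $N_j=N(\delta t_j/4)$.

Call an element of $G$, or a path in $G$, *uniform at scale $t$* if its conjugates by all $(y,t)$, $y\in\mathbb R^k$, lie in a compact set depending only on $\mathcal K$. Inverses and products of boundedly many uniform elements are uniform.

**Lemma 7.** *For each $j$ there is $g_j\in G$, uniform at scale $t_j$ and supported in $N_{j+1}$, such that $F_{t_{j+1}}g_j=F_{t_j}$ on $N_j$.*

*Proof.* Rescale the source so that $t_j=1$. The paths
$$S^y_\tau=s(y,\Lambda^\tau)^{-1}s(y,1)\in G,\qquad y\in\mathbb R^k,$$
each conjugated by its own $(y,1)$, lie in a compact set. Choose $\theta\in(0,\delta)$ so that $S^y_\tau(B(y,\theta))\subset B(y,\delta)$ for all $y$ and $\tau$. By (4), the map $T_\tau=F_{\Lambda^\tau}^{-1}F_1$ is defined on $N(\theta)$ and equals $S^y_\tau$ on $B(y,\theta)$. By (5), the endpoint $T=F_\Lambda^{-1}F_1$ is defined on all of $N(\delta)$, equals $S^y_1$ on $B(y,\delta)$, and has image in $N(\delta\Lambda/4)$.

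*Step 1: agreement on a thin tube.* Tile $\mathbb R^k$ by congruent grid cubes of diameter less than $\theta/4$, coloured by parity. We construct a uniform path $P_\tau$ in $G$ that starts at the identity, is supported in $N(\theta)$, and equals $T_\tau$ on the $\varepsilon$-neighbourhood of the cubes of the colours treated so far. Initially $P_\tau$ is the identity and $\varepsilon=\theta$.

Fix $\delta_1>0$ smaller than $\varepsilon/2$ and smaller than half the side length. For each cube $Q$ of the next colour, with least corner $y$, apply Lemma 2 to the path $P_\tau^{-1}S^y_\tau$, with $K=Q$ and parameter $\delta_1$. After translating $y$ to $0$, we use the same instance of the lemma for all $Q$. The resulting paths $U^Q_\tau$ have disjoint supports, and
$$P'_\tau=P_\tau\prod_QU^Q_\tau$$
is uniform and supported in $N(\theta)$. It equals $T_\tau$ on a neighbourhood of fixed size of each new cube.

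Let $z$ be within $\varepsilon/2$ of an earlier cube. If $z$ is within $\delta_1$ of a new cube $Q$, then $P_\tau=T_\tau=S^y_\tau$ on $B(z,\delta_1)$ for all $\tau$, so $U^Q_\tau z=z$. Thus $P'_\tau z=P_\tau z$ in every case. This completes the inductive step, with a smaller $\varepsilon$.

After the last colour, $P=P_1$ is uniform, supported in $N(\theta)$, and equal to $T$ on $N(\varepsilon)$.

*Step 2: widening the tube.* Fix $q\in G$ of the form $(x,v)\mapsto(x,\lambda(|v|)v/|v|)$ that is supported in $N(\delta/2)$ and maps $N(\delta/4)$ into $N(\varepsilon)$. Let $w=Tq^{-1}T^{-1}$ on $T(N(\delta))$, and let $w$ be the identity elsewhere. Since $T$ moves points a bounded distance, $T(\overline{N(\delta/2)})$ is closed. Hence $w\in G$.

To see that $w$ is uniform, let $z\in\overline{N(\delta/2)}$ and $y=\pi z$. The cylinder $\{|x-y|<\delta/2,\ |v|<3\delta/4\}$ lies in $B(y,\delta)$ and is invariant under $q$. So $w=S_1^yq^{-1}(S_1^y)^{-1}$ on its image under $S^y_1$, and this image contains a ball of fixed radius about $Tz$. Therefore $w$ and $w^{-1}$ have bounded displacement and a fixed modulus of continuity.

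Put $g_j=wPq$. It is uniform and supported in $N(\delta)\cup T(N(\delta))\subset N(\delta\Lambda/4)$. For $z\in N(\delta/4)$ we have $Pqz=Tqz$, so $g_jz=Tz$. ∎

**Proof of Theorem E.** For $z\in N_J$ define
$$\Phi(z)=F_{t_J}\,g_{J-1}\,g_{J-2}\,g_{J-3}\cdots(z).$$
Each point $z$ is fixed by all $g_j$ with $j$ sufficiently negative, so the composition is finite at $z$. Each $g_j$ with $j<J$ preserves $N_J$, and $F_{t_{J+1}}g_J=F_{t_J}$ on $N_J$. Hence the definition does not depend on $J$. We obtain an injective map $\Phi:\mathbb R^n\to\mathbb R^n$ that extends $f$.

*Local form of $\Phi$.* Let $z\notin\mathbb R^k$, and put $r=\operatorname{dist}(z,\mathbb R^k)$ and $\alpha=(\pi z,r)$. Let $J$ be least with $3r/2\le\delta t_J/4$. Then $t_J\simeq r$ and $B(z,r/2)\subset N_J\setminus N_{J-2}$. On this ball $\Phi=F_{t_J}h$, where $h=g_{J-1}g_{J-2}$ is uniform at scale $t_J$.

Put $y=\pi h(z)$. Then $|h(z)-y|<\delta t_J/4$, and $(y,t_J)$ is at bounded distance from $\alpha$. By uniformity, $h(B(z,\theta r))\subset B(y,\delta t_J)$ for a fixed $\theta\in(0,1/2)$. Set $\Psi=s(y,t_J)h$. By (4),
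$$\Phi=\Psi\ \text{ on }B(z,\theta r),\quad\text{where }\Psi\in E_f\text{ and }\Psi^\alpha\text{ lies in a fixed compact subset of }\mathrm{Top}.\tag{6}$$

Write $\Sigma=f(\mathbb R^k)$. The point $\alpha^{-1}z$ is a unit vector normal to $\mathbb R^k$. The homeomorphism $\Psi^\alpha$ fixes $0$ and maps $\mathbb R^k$ onto $\beta_\alpha^{-1}\Sigma$. So compactness in (6) gives
$$\operatorname{dist}(\Phi z,\Sigma)\simeq|\Phi z-f(\pi z)|\simeq\rho(\pi z,r).\tag{7}$$
By (6) and (7), $\Phi$ is continuous, including on $\mathbb R^k$. It is also proper: if $\Phi z$ is bounded, then (7) bounds $f(\pi z)$ and $f(\pi z+re_1)$, and hence bounds $z$. By invariance of domain, $\Phi$ is a homeomorphism of $\mathbb R^n$.

Again by (6) and (7), for $0<\varepsilon<\theta$,
$$B\big(\Phi z,\,c'(\varepsilon)\operatorname{dist}(\Phi z,\Sigma)\big)\subset\Phi\big(B(z,\varepsilon r)\big)\subset B\big(\Phi z,\,\omega'(\varepsilon)\operatorname{dist}(\Phi z,\Sigma)\big),$$
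where $c'>0$ and $\omega'(\varepsilon)\to0$ as $\varepsilon\to0$. Thus, on each component of $\mathbb R^n\setminus\mathbb R^k$, the map $\Phi$ and its inverse have a fixed modulus of continuity in the quasihyperbolic metrics.

*Approximation.* Apply (Q6) on each component to get $\Phi'$, and put $\Phi'=f$ on $\mathbb R^k$. Since $\Phi'$ is at quasihyperbolic distance at most $1$ from $\Phi$, it also satisfies (7). So it is a homeomorphism of $\mathbb R^n$. It is $K(\mathcal K)$-quasiconformal off $\mathbb R^k$. The set $\mathbb R^k$ is removable [V1, Theorem 35.1], so $\Phi'$ is $K(\mathcal K)$-quasiconformal.

If $f$ is $L$-bi-Lipschitz, then $\rho(\pi z,r)\simeq r$. By (7), $\Phi'$ is then locally $L'$-bi-Lipschitz off $\mathbb R^k$, with $L'=L'(\mathcal K,L)\ge L$. Split any segment meeting $\mathbb R^k$ at its first and last points in $\mathbb R^k$, and use $f$ for the middle part. This shows that $\Phi'$ is $L'$-Lipschitz. The same argument with $\Sigma$ applies to the inverse. (The passage from quasiconformal to bi-Lipschitz extensions follows [TV5].) ∎

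## 8. Proofs of Theorems C, D and A

### Proof of Theorem C

**(iii) ⇒ (i).** Apply Theorem E to the closure of the set of rescalings of $f$.

**(ii) ⇒ (iii), and the bounds.** Let $\mathcal K$ be the closure of the set of all normalized $\eta$-quasisymmetric embeddings whose images have $(1,C)$-uniform complement. It is compact and closed under rescaling. By Theorem E, it suffices to show that each $g\in\mathcal K$ is flat.

Write $g=\lim f_i$ with $f_i$ in that set, and let $\gamma$ be a loop in $\mathbb R^n\setminus g(\mathbb R^k)$. For some $\varepsilon>0$ and all large $i$, the distance from $\gamma$ to $f_i(\mathbb R^k)$ is at least $\varepsilon$. The discs $D_i$ given by (1) lie in a fixed ball and have distance at least $\varepsilon/(C+1)$ from $f_i(\mathbb R^k)$. For large $i$ they therefore miss $g(\mathbb R^k)$. Since $0\in f_i(\mathbb R^k)$, they satisfy
$$\operatorname{diam}D_i\le C\operatorname{diam}\gamma,\qquad\operatorname{dist}(0,D_i)\ge\frac{\operatorname{dist}(0,\gamma)}{C+1}.$$
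The first inequality gives the 1-LCC property at finite points, and the second gives it at $\infty$. By (Q1), $g$ is flat.

**(i) ⇒ (ii).** Quasiconformal maps of $\mathbb R^n$ are quasisymmetric, so they preserve (1) up to a change of constant. It remains to check (1) for $\Sigma=\mathbb R^k$.

Push a loop of diameter $r$ along $(x,v)\mapsto(x,v+\tau v/|v|)$, $0\le\tau\le r$. The new loop has diameter at most $3r$ and lies in $\{|v|\ge r\}$. If it has a point with $|v|\ge4r$, cone it to that point. Otherwise contract it in a set $\overline B^k(x_0,r)\times\{r\le|v|\le4r\}$, whose components are simply connected because $n-k\ne2$. The resulting disc satisfies (1) with an absolute constant. ∎

### Proof of Theorem D

Suppose there are $M$ and $\sigma<n-2$ such that each subset of $f(\mathbb R^k)$ of diameter at most $r$ can be covered by $M(r/r')^\sigma$ balls of radius $r'$, whenever $0<r'<r$. Then the image of any limit $g$ of rescalings of $f$ has the same property, with a larger $M$.

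For a piecewise linear disc $D\subset\mathbb R^n$, the difference set $g(\mathbb R^k)-D$ has Hausdorff dimension at most $\sigma+2<n$. So almost every translate of $D$ misses $g(\mathbb R^k)$. Such discs are dense in $C(D^2,S^n)$. Thus $g$ lies in all the sets $O_{m,j}$ in the proof of Lemma 4, and so $g$ is flat. Theorem C now gives the quasisymmetric assertion.

For the bi-Lipschitz assertion, let $\mathcal K$ consist of all normalized embeddings that are $L$-bi-Lipschitz up to a scale factor. This set is compact and closed under rescaling. Its members are flat by the argument above, with $\sigma=k$. Apply Theorem E. ∎

### Proof of Theorem A

**(a) ⇒ (b).** This follows as in (i) ⇒ (ii), by pushing loops radially away from the round sphere. See also [HY].

**(b) ⇒ (c).** If $\gamma\subset\Delta_\varepsilon$, the disc in (1) lies in $\Delta_{\varepsilon/(C+1)}$.

**(c) ⇒ (b).** MacManus [Ma] proved that the complementary components of a quasisymmetric $(n-1)$-sphere are uniform domains, quantitatively. So their quasihyperbolic metrics are Gromov hyperbolic, and their quasihyperbolic geodesics are uniform curves [BHK, Theorems 2.10 and 3.6]. In particular, a point $z'$ on a geodesic from $w$ to $w'$ satisfies
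$$|z'-w|\lesssim|w-w'|,\qquad\operatorname{dist}(z',\{w,w'\})\lesssim\operatorname{dist}(z',\Sigma).\tag{8}$$

Let $\gamma$ be a loop missing $\Sigma$. If $\operatorname{diam}\gamma\le\frac12\operatorname{dist}(\gamma,\Sigma)$, cone it to one of its points. Otherwise divide it into arcs of quasihyperbolic diameter at most $1$, and join the division points by geodesics to one fixed point of $\gamma$. By hyperbolicity, consecutive geodesics stay within bounded distance of each other. Join them by short rungs at unit intervals. This reduces the filling of $\gamma$ to the filling of finitely many loops of bounded quasihyperbolic diameter, each through a point $z'$ of one of the geodesics.

Put $r=\operatorname{dist}(z',\Sigma)$. Such a loop has diameter $\lesssim r$ and distance $\gtrsim r$ from $\Sigma$. By (2), it bounds a disc with the same two properties. By (8), $\operatorname{dist}(z',\gamma)\lesssim r\lesssim\operatorname{diam}\gamma$. Together these discs form a disc satisfying (1).

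**(b) ⇒ (a).** Assume $0\in\Sigma$ and let $\iota(z)=z/|z|^2$, so that $|\iota z-\iota w|=|z-w|/(|z||w|)$. We first check that the complement of $\Sigma'=\iota(\Sigma\setminus\{0\})$ satisfies (1). A loop in this complement can be moved slightly off $0$. So it suffices to treat loops $\iota\gamma$ with $\gamma\subset\mathbb R^n\setminus\Sigma$. Let $D$ be the disc given by (1) for $\gamma$, and put $m=\operatorname{dist}(0,\gamma)$. Then $|z|\ge m/(C+1)$ on $D$.

If $\operatorname{diam}\gamma\le m$, then $\operatorname{diam}\iota D\lesssim m^{-2}\operatorname{diam}\gamma\lesssim\operatorname{diam}\iota\gamma$. Otherwise $\operatorname{diam}\iota D\lesssim1/m\le3\operatorname{diam}\iota\gamma$. This is the first inequality in (1).

For the second, let $z\in D$ and $a\in\Sigma\setminus\{0\}$. We need a point $w\in\gamma$ for which
$$\frac{|\iota z-\iota w|}{|\iota z-\iota a|}=\frac{|z-w|\,|a|}{|w|\,|z-a|}$$
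is bounded.

* If $\operatorname{dist}(z,\gamma)\le|z|/2$, take $w$ nearest to $z$. Then $|w|\ge|z|/2$ and $|a|\le|z|+|z-a|$, so the ratio is at most $2C+1$.
* Otherwise $|z-a|\ge|z|/(2C)$, so $|a|\le(2C+1)|z-a|$. Take $w\in\gamma$ of largest norm. Then $|z-w|\le\operatorname{diam}D\le2C|w|$, and the ratio is at most $2C(2C+1)$.

Now let $f:S^{n-1}\to\Sigma$ be a quasisymmetric homeomorphism. Choose a Möbius map $\mu$ that takes $\mathbb R^{n-1}\cup\{\infty\}$ onto $S^{n-1}$ and $\infty$ to $f^{-1}(0)$. The map $\iota f\mu$ is quasimöbius and fixes $\infty$. It is therefore quasisymmetric on $\mathbb R^{n-1}$, quantitatively [V2]. By Theorem C it has a quasiconformal extension $F$.

Then $\iota F\mu^{-1}$ is a quasiconformal homeomorphism of $\mathbb R^n\cup\{\infty\}$ that extends $f$. Precompose it with a Möbius map preserving $S^{n-1}$, chosen so that the composition fixes $\infty$. This shows that $\Sigma$ is a quasisphere. All constants depend only on the stated data. ∎

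## References

AASF stands for *Ann. Acad. Sci. Fenn. Math.* (formerly Ser. A I).

[Ah] L. Ahlfors, Quasiconformal reflections, *Acta Math.* 109 (1963).

[AV] P. Alestalo, J. Väisälä, Uniform domains of higher order II, AASF 21 (1996).

[Bg] R. H. Bing, A surface is tame if its complement is 1-ULC, *Trans. AMS* 101 (1961).

[BHK] M. Bonk, J. Heinonen, P. Koskela, Uniformizing Gromov hyperbolic spaces, *Astérisque* 270 (2001).

[Bi] C. Bishop, A quasisymmetric surface with no rectifiable curves, *Proc. AMS* 127 (1999).

[BK] M. Bonk, B. Kleiner, Quasisymmetric parametrizations of two-dimensional metric spheres, *Invent. Math.* 150 (2002).

[Bo] N. Bourbaki, *General Topology*, Chapters 5–10.

[DK] M. Dymond, V. Kaluža, Extending bilipschitz mappings between separated nets, arXiv:2507.22007.

[DT] G. David, T. Toro, Reifenberg flat metric spaces, snowballs, and embeddings, *Math. Ann.* 315 (1999).

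[DV] R. Daverman, G. Venema, *Embeddings in Manifolds*, AMS, 2009.

[Ef] E. Effros, Transformation groups and C\*-algebras, *Ann. of Math.* 81 (1965).

[EK] R. Edwards, R. Kirby, Deformations of spaces of imbeddings, *Ann. of Math.* 93 (1971).

[Ge] F. Gehring, Extension theorems for quasiconformal mappings in n-space, *J. Analyse Math.* 19 (1967).

[GV] D. Gauld, J. Väisälä, Lipschitz and quasiconformal flattening of spheres and cells, AASF 4 (1978/79).

[HY] J. Heinonen, S. Yang, Strongly uniform domains and periodic quasiconformal maps, AASF 20 (1995).

[Ki] R. Kirby, Stable homeomorphisms and the annulus conjecture, *Ann. of Math.* 89 (1969).

[La] R. Lashof, Embedding spaces, *Illinois J. Math.* 20 (1976).

[Ma] P. MacManus, The complement of a quasimöbius sphere is uniform, AASF 21 (1996).

[Me] D. Meyer, Snowballs are quasiballs, *Trans. AMS* 362 (2010).

[Mi] I. Mineyev, Higher dimensional isoperimetric functions in hyperbolic groups, *Math. Z.* 233 (2000).

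[Si] L. Siebenmann, Deformation of homeomorphisms on stratified sets, *Comment. Math. Helv.* 47 (1972).

[Tu] P. Tukia, Extension of quasisymmetric and Lipschitz embeddings of the real line into the plane, AASF 6 (1981).

[TV1] P. Tukia, J. Väisälä, Quasisymmetric embeddings of metric spaces, AASF 5 (1980).

[TV2] P. Tukia, J. Väisälä, Lipschitz and quasiconformal approximation and extension, AASF 6 (1981), 303–342.

[TV3] P. Tukia, J. Väisälä, Quasiconformal extension from dimension n to n+1, *Ann. of Math.* 115 (1982).

[TV4] P. Tukia, J. Väisälä, Extension of embeddings close to isometries or similarities, AASF 9 (1984).

[TV5] P. Tukia, J. Väisälä, Bilipschitz extensions of maps having quasiconformal extensions, *Math. Ann.* 269 (1984).

[V1] J. Väisälä, *Lectures on n-Dimensional Quasiconformal Mappings*, Lecture Notes in Math. 229, 1971.

[V2] J. Väisälä, Quasimöbius maps, *J. Analyse Math.* 44 (1984/85).

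[VW1] V. Vellis, J.-M. Wu, Sets of constant distance from a Jordan curve, AASF 39 (2014); arXiv:1311.2104.

[VW2] V. Vellis, J.-M. Wu, Quasisymmetric spheres over Jordan domains, *Trans. AMS* 368 (2016).
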